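\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inc}{\mathrm{in}}
\title{Price's law to all orders and for all angular modes for the Teukolsky equation on subextremal Kerr black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the Teukolsky equation of arbitrary spin $s\in\frac12\Z$ on a Kerr black hole with $|a|<M$, for smooth and rapidly decaying initial data. We prove that the solution has a complete late time expansion in powers of time and of its logarithm, from the event horizon to null infinity. This gives Price's law with the optimal remainder, including for data with a large azimuthal number. We also determine the exact decay rate of every spherical harmonic component of the solution as a function of the multipole of the data. This proves the mode coupling rates predicted by Barack--Ori and Hod, in the form later corrected with the help of numerical simulations.

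The proof combines known resolvent estimates with a study of the monodromy and of the Stokes multiplier of the radial equation near zero energy.
\end{abstract}

\section{Introduction}
The Teukolsky equation describes scalar, neutrino, electromagnetic and gravitational perturbations of a rotating black hole. The decay of such perturbations underlies the recent proofs of the stability of subextremal Kerr spacetimes \cite{Hi26,Sz}. On the Schwarzschild background, Price \cite{Pr} predicted that the mode of degree $\ell$ decays like $t^{-2\ell-3}$. This is now a theorem, see Angelopoulos--Aretakis--Gajic \cite{AAGrn}, Hintz \cite{Hi} and Ma--Zhang \cite{MZs}.

On the Kerr background, the leading term of the full solution was obtained for $s=0$ by Hintz \cite{Hi} and by Angelopoulos--Aretakis--Gajic \cite{AAG}. Ma--Zhang \cite{MZ} treated $s=\pm1,\pm2$, for small $|a|$ and conditionally for $|a|<M$. Millet \cite{Mi} treated all spins and all $|a|<M$. For $s\ne0$, the remainder in these results is smaller than the leading term by a factor $t^{-\epsilon}$.

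Much less has been proved about higher modes, which are coupled when $a\neq0$. Their decay rates were predicted by Barack--Ori \cite{BO} and Hod \cite{Hod}. The predictions were tested and corrected by Zengino\u glu--Khanna--Burko \cite{ZKB}, Harms--Bernuzzi--Br\"ugmann \cite{HBB} and Csuk\'as--R\'acz--T\'oth \cite{CRT}. To our knowledge, the only rigorous asymptotics beyond the lowest mode are those of \cite{AAG}. They concern $s=0$ and the projections $\ell=0$, $\ell=1$ and $\ell\ge2$; the rates for general $\ell$ are stated there without proof. Higher order terms in time have been computed mode by mode, without error estimates, by Casals--Kavanagh--Ottewill \cite{CKO} and Casals--Kavanagh--Neef--Ottewill \cite{CKNO}. Complete expansions are known for radiation fields on non trapping spacetimes \cite{BVW} and for the low energy resolvent of short range Schr\"odinger operators \cite{Su}.

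In this paper we obtain all the terms of the late time expansion and all the mode coupling rates, for every spin and every $|a|<M$.

\subsection{Main results}
We use ingoing Kerr coordinates $(v,r,\omega)$ with $\omega=(\theta,\phi)$, and the retarded time
\[\tau=v-h(r),\qquad h(r)=2r+4M\log r .\]
We write $\Delta_r=r^2-2Mr+a^2=(r-r_+)(r-r_-)$ and $d=r_+-r_->0$. As in \cite{Mi}, $\Sigma_0=\{v=h_0(r)\}$ is a spacelike hypersurface which crosses the future horizon and is a Boyer--Lindquist slice for large $r$. We consider the Cauchy problem
\[T_su=0,\qquad u|_{\Sigma_0}=u_0,\qquad \partial_vu|_{\Sigma_0}=u_1,\]
where $T_s$ is the operator \eqref{Ts}. The data belong to the Fr\'echet space $\mathscr S$ of pairs which are smooth on $\{r\ge r_+\}$ and decay, with all their derivatives, faster than any power of $r$.

The notation $u=O(W)$ means that $|Zu|\le C_ZW$ for $r\ge r_+$ and large $\tau$, whenever $Z$ is a product of $\tau\partial_\tau$, $r\partial_r$ (at fixed $\tau$) and angular derivatives. The spin weighted spherical harmonics are denoted by $Y_{\ell m}$, with $\ell\in|s|+\N$, $m\in s+\Z$, $|m|\le\ell$. We set
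\begin{gather*}
W_\ell=\frac{r^{\ell+s}}{\tau^{\ell+2-s}(\tau+r)^{\ell+1+s}},\qquad
\mathfrak p_\ell=-\partial_\tau\frac1{\tau^{\ell+1-s}(\tau+2r)^{\ell+1+s}},\\
C_\ell=(-1)^{\ell-s+1}\,2^{2\ell+2}M\,\frac{(\ell-s)!\,(\ell+s)!}{(2\ell+1)!},\\
P_{\ell m}(r)=\sum_{n=0}^{\ell+s}(r-r_+)^n\prod_{j=n}^{\ell+s-1}\frac{(j+1)\big((j+1-s)d+2iam\big)}{(\ell+s-j)(\ell+1-s+j)} .
\end{gather*}
Note that $r^{\ell+s}\mathfrak p_\ell$ is comparable to $W_\ell$. The numbers $Q_{\ell m}(0)$ below are explicit nonzero linear functionals of the data, defined in \eqref{defQ}.

\begin{theorem}\label{thmPrice}
Assume that $\ell=|s|$, or that $\ell\in|s|+\N$ and the data only contain azimuthal numbers $|m|\ge\ell$. Then
\[u=C_\ell\,\mathfrak p_\ell(\tau,r)\sum_{|m|\le\ell}Q_{\ell m}(0)P_{\ell m}(r)Y_{\ell m}+O\Big(W_\ell\,\frac{\log(2+\min(r,\tau))}{\tau}\Big).\]
Moreover, with $c=2^{-\ell-1-s}(\ell+1-s)C_\ell\sum_mQ_{\ell m}(0)Y_{\ell m}$,
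\[\lim_{r\to\infty}ru=c\,\tau^{s-\ell-2}\Big(1-2M(\ell+2-s)\frac{\log\tau}\tau\Big)+O(\tau^{s-\ell-3}).\]
In particular, the relative error $\tau^{-1}\log\tau$ cannot be improved.
\end{theorem}

\begin{theorem}\label{thmFull}
There exist $U_{nj}(r,\omega)$ and $V_{nj}(\varsigma,\omega)$, $0\le j\le n$, with $U_{nj}$ smooth for $r\ge r_+$ and $V_{nj}$ smooth for $\varsigma>0$ and continuous up to $\varsigma=0$, such that for every $N$:
\begin{align*}
u&=\sum_{j\le n<N}\frac{(\log\tau)^j}{\tau^{2|s|+3+n}}\,U_{nj}(r,\omega)+O\Big(W_{|s|}\Big(\frac{r\log\tau}\tau\Big)^N\Big)&&\text{for }r\le\tau,\\
u&=\frac1r\sum_{j\le n<N}\frac{(\log\tau)^j}{\tau^{|s|-s+2+n}}\,V_{nj}\Big(\frac\tau r,\omega\Big)+O\Big(W_{|s|}\Big(\frac{\log\tau}{\min(r,\tau)}\Big)^N\Big)&&\text{for }r\ge\tau^{1/2}.
\end{align*}
\end{theorem}
Together, these two expansions describe $u$ on the whole exterior up to any inverse power of $\tau$.

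To state the result on mode coupling, we fix $(\ell,m)$ and set $\ell_0=\max(|m|,|s|)$, except that $\ell_0=|m|+1$ when $s=0$ and $\ell-|m|$ is odd. We consider three classes of data in $\mathscr S$:
\[\text{(G) all data;}\qquad\text{(D) }u_0=0,\ u_1=g(r)Y_{\ell'm};\qquad\text{(S) }u_0=g(r)Y_{\ell'm},\ u_1=0.\]
If $s=0$ we assume that $\ell-\ell'$ is even, since otherwise $\langle u,Y_{\ell m}\rangle=0$ by parity.

\begin{theorem}\label{thmCoupling}
Let $0<|a|<M$. Define $n$ and $n_{\mathscr I}$ by
\[
\begin{array}{|c|ll|l|}\hline
 & n & & n_{\mathscr I}\\ \hline
\mathrm{(G)} & \ell+\ell_0+3 & & \ell+2-s\\ \hline
 & \ell+\ell'+3 & \text{if }\ell'=\ell_0 & \ell+3-s\ \text{ if }m=0\\
\mathrm{(D)} & \ell+\ell'+3 & \text{if }\ell'=\ell_0+1,\ m=0 & \qquad\text{and }\ell=\ell_0=\ell'-1,\\
 & \ell+\ell'+2 & \text{if }\ell'=\ell_0+1,\ m\ne0 & \max(\ell+2,\ell')-s\\
 & \ell+\ell'+1 & \text{if }\ell'\ge\ell_0+2 & \qquad\text{otherwise}\\ \hline
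\mathrm{(S)} & \ell+\ell'+3 & \text{if }\ell'=\ell_0 & \max(\ell+2,\ell'+1)-s\\
 & \ell+\ell'+2 & \text{if }\ell'>\ell_0 & \\ \hline
\end{array}
\]
At $r=r_+$, replace $n$ by $n+1$ if $m=0$ and $s>0$. Then for each fixed $r\ge r_+$,
\begin{align*}
\langle u,Y_{\ell m}\rangle_{L^2(\mathbb S^2)}&=c_r\,\tau^{-n}+O(\tau^{-n-1}\log\tau),\\
\lim_{r\to\infty}r\langle u,Y_{\ell m}\rangle_{L^2(\mathbb S^2)}&=c_{\mathscr I}\,\tau^{-n_{\mathscr I}}+O(\tau^{-n_{\mathscr I}-1}\log\tau),
\end{align*}
where $c_r$ and $c_{\mathscr I}$ are continuous linear functionals of the data. In each class, $c_{\mathscr I}$ and $c_{r_+}$ are not identically zero, and neither is $c_r$ when $P_{\ell_0m}(r)\ne0$. Thus these rates are attained for all data outside a closed hyperplane.
\end{theorem}

\begin{remark}
For $\ell=|s|$, the profile in Theorem \ref{thmPrice} is the one found in \cite{MZ} and \cite[Corollary 8.5]{Mi}. The logarithmic term at null infinity was proved for scalar waves in spherical symmetry in \cite{AAGlog}, announced for scalar waves on Kerr in \cite{AAG}, and predicted for nonzero spin in \cite{CKNO}. The rates (D) are those listed in \cite[(37)--(39)]{CRT}, with the corrections of \cite{HBB} to the formulas of \cite{Hod}. Away from the horizon, the rates (S) are those listed for $m=0$ in \cite[(41)--(42)]{CRT}. On the horizon we find the additional power only for $s>0$.
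\end{remark}

\begin{remark}
By the Banach--Steinhaus theorem, the constant in each estimate is bounded by one seminorm of the data. Each estimate therefore extends to data with enough, but finite, regularity and decay. We do not treat the extremal case $|a|=M$, nor the slowly decaying data of \cite[Theorem 1.1]{Mi}.
\end{remark}

\subsection{Method of proof}
We show that, up to $O(r^{-1}\tau^{-N})$, the solution is a finite sum of integrals along a cut in the frequency plane (Theorem \ref{thmRep}). Integrals of this form go back to Leaver \cite{Le} and are the starting point of \cite{Hod,CKO,CKNO}. Three points have to be addressed in order to justify and use them.
\begin{enumerate}
\item High frequencies and high spheroidal modes must be negligible. For this we use the resolvent estimates of \cite{Mi} and iterate the zero energy inverse, as in \cite{Hi,Mi}. Non compactly supported data are handled by time inversion, as in \cite{AAG}.
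\item The radial solutions must be controlled to all orders in the frequency $p$, uniformly in $r$. After removing the monodromy, they are holomorphic functions of $1/r$ and $pr$. (Monodromy methods were used for black hole scattering in \cite{CLMR}.)
\item The jump across the cut must be computed. A complex translation of $r$ turns the radial equation into a Whittaker equation up to $O(p^2)$, and this gives the jump explicitly.
\end{enumerate}
The sharpness in Theorem \ref{thmCoupling} then follows from a positivity property of the spheroidal harmonics and from the linear independence of the competing contributions.

\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{secFrame} recalls the results of \cite{Mi} and treats the angular operator.
\item Section \ref{secRad} analyses the radial equation near zero energy.
\item Section \ref{secCauchy} defines the functionals of the data.
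\item Section \ref{secContour} proves the integral representation.
\item Section \ref{secProofs} deduces the three theorems.
\end{itemize}

\section{Analytic framework}\label{secFrame}
\subsection{The Teukolsky operator}
Let $\Delta^{[s]}=-\frac1{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta-\frac1{\sin^2\theta}(\partial_\phi+is\cos\theta)^2$, so that $\Delta^{[s]}Y_{\ell m}=(\ell(\ell+1)-s^2)Y_{\ell m}$. In the horizon regular trivialization of \cite[Section 3]{Mi},
\begin{equation}\label{Ts}
\begin{split}
T_s={}&\Delta^{[s]}+s-a^2\sin^2\theta\,\partial_v^2+2ias\cos\theta\,\partial_v-2a\partial_v\partial_\phi-\Delta_r\partial_r^2\\
&-2\big((1-s)(r-M)+a\partial_\phi+(r^2+a^2)\partial_v\big)\partial_r-2(1-2s)r\partial_v .
\end{split}
\end{equation}
In the coordinates $(\tau,r,\omega)$ this becomes
\begin{equation}\label{Tscri}
T_su=2\,\partial_\tau\, r\partial_r(ru)+T'u,
\end{equation}
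where $T'$ is a polynomial in $\partial_\tau$, $r\partial_r$ and angular derivatives, with coefficients smooth in $(1/r,\omega)$. We denote by $\hat T(p)$ the operator \eqref{Ts} with $\partial_v$ replaced by $p\in\C$, and set $\cT(p)=e^{ph}\hat T(p)e^{-ph}$ and $\hat f(p)=\int e^{-pv}f\dd v$.

\begin{lemma}\label{lemUp}
If $T_su=0$ for large $\tau$ and $u=O(r^{-1/2}\tau^{-N-1})$ with $N\ge1$, then $u=O(r^{-1}\tau^{-N})$ and $ru$ has a limit as $r\to\infty$.
\end{lemma}
\begin{proof}
Integrating \eqref{Tscri} from $\tau=+\infty$ gives $r\partial_r(ru)=O(r^{-1/2}\tau^{-N})$. We then integrate in $r$ from $r_+$.
\end{proof}

\subsection{Resolvent estimates}
Let $X=[r_+-\epsilon,\infty)\times\mathbb S^2$ with $\epsilon>0$ small. Let $\cH^\alpha$ be the space of smooth spin weighted functions $g$ on $X$ such that $r^\alpha Zg\in L^2(r^{-1}\dd r\dd\omega)$ for all products $Z$ of $r\partial_r$ and angular derivatives. We write $\|g\|_{n,\alpha}$ for the norm involving at most $n$ derivatives. Elements of $\cH^\alpha$ are $O(r^{-\alpha})$, and $\cT(p)$ maps $\cH^\alpha$ to $\cH^{\alpha-1}$ by \eqref{Tscri}. Data are extended smoothly to $X$; the extension does not affect the solution for $r\ge r_+$.

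The following results are our only input on the global behavior of $T_s$.

\begin{theorem}[Millet \cite{Mi}]\label{thmMi}
Let $|a|<M$ and $s\in\frac12\Z$.
\begin{enumerate}
\item[(a)] For $p\in i\R\setminus\{0\}$ and $g\in\cH^{1/2}$, the equation $\cT(p)w=g$ has a unique solution $w=R(p)g\in\cH^{1/2}$. It is smooth in $p$, and for all $k,n$ there exist $n',C$ such that
\[\|\partial_p^kR(p)g\|_{n,1/2}\le C(|p|^{-k}+|p|^{n'})\|g\|_{n',1/2}.\]
\item[(b)] For $f\in C_c^\infty(\R\times X)$, the solution of $T_su=f$ which vanishes in the past is
\[u=\frac1{2\pi i}\int_{i\R}e^{p\tau}R(p)e^{ph}\hat f(p)\dd p .\]
\item[(c)] Let $L\in|s|+\N$ and $0<\alpha<L+1-s$. If $g\in\cH^\alpha$ contains no harmonic of degree $\le L$, then $\cT(0)w=g$ has a solution $w\in\cH^\alpha$ with the same property.
\item[(d)] Cauchy data in $\cH^3\times\cH^3$ give a solution which is $O(r^{-1/2})$.
\end{enumerate}
\end{theorem}
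In the numbering of the February 2023 version of \cite{Mi}, (a) is contained in Propositions 7.1 and 7.7, (b) is the representation formula of Section 8, (c) is Lemma 7.12, and (d) follows from Corollary 8.3. In the notation used there, $p=-i\sigma$ and $\cH^\alpha=\overline H_{(b)}^{\infty,\alpha-3/2}$. The coordinates $\mathfrak t,\varphi$ of \cite{Mi} differ from $\tau,\phi$ by smooth functions of $1/r$, which does not change these statements.

\subsection{Spheroidal harmonics}
The operator
\[\mathcal A(p)=\Delta^{[s]}+s+2iasp\cos\theta+a^2p^2\cos^2\theta\]
commutes with $\hat T(p)$ and $\partial_\phi$. It is a bounded holomorphic perturbation of $\mathcal A(0)$, whose eigenvalues are simple for each fixed $m$. For small $p$ it therefore has holomorphic eigenvalues $E_{\ell m}(p)$ and smooth eigenfunctions $S_{\ell m}(p)$, with $S_{\ell m}(0)=Y_{\ell m}$.

Let $(g,S_{\ell m})$ be the integral of $g$ against the function obtained from $S_{\ell m}$ by changing $e^{im\phi}$ into $e^{-im\phi}$. We normalize by $(S_{\ell m},S_{\ell m})=1$. The spectral projectors are then $\Pi_{\ell m}(p)g=(g,S_{\ell m})S_{\ell m}$.

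We fix $m$ and drop it from the notation. With real polar parts and suitable signs for the $Y_\ell$, we have the classical relation
\[\cos\theta\,Y_\ell=c_{\ell+1}Y_{\ell+1}+b_\ell Y_\ell+c_\ell Y_{\ell-1},\qquad b_\ell=-\frac{ms}{\ell(\ell+1)},\]
where $c_\ell>0$ for $\ell>\max(|m|,|s|)$ and $c_{\max(|m|,|s|)}=0$. Fractions with denominator $\ell(\ell+1)$ are read as $0$ when $\ell=0$. In particular $E_\ell'(0)=2iasb_\ell$. We write $S_k=\sum_\ell S_k^\ell\, Y_\ell$.

\begin{lemma}\label{lemAng}
We have $S_k^\ell(p)=O(p^{|\ell-k|})$, and $S_k^\ell=0$ if $s=0$ and $\ell-k$ is odd. Let $a\ne0$ and $n\in\N$, with $n$ even if $s=0$. Then $S_k^{k+n}$ vanishes at $p=0$ exactly to order $n$.
\end{lemma}
\begin{proof}
By induction in the eigenvalue equation, the coefficient of $p^j$ in $S_k$ only contains degrees $\ell$ with $|\ell-k|\le j$. For $s=0$, $\mathcal A(p)$ preserves parity. Write
\[S_k^{k+n}=(-iap)^nc_{k+1}\cdots c_{k+n}\,e_n+O(p^{n+1}).\]
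The coefficient of $p^nY_{k+n}$ in the eigenvalue equation gives
\[n(2k+n+1)e_n=2s\,e_{n-1}+e_{n-2},\qquad e_0=1,\quad e_{-1}=0 .\]
Hence $(\operatorname{sgn}s)^ne_n>0$ if $s\ne0$, and $e_{2n}>0$ if $s=0$.
\end{proof}

\begin{lemma}\label{lemHigh}
Let $N\ge1$, $L\ge N+|s|+3$ and $\Pi(p)=1-\sum_{\ell\le L}\sum_m\Pi_{\ell m}(p)$. Let $g(p)$ be holomorphic near $0$ with values in $\bigcap_\alpha\cH^\alpha$, and assume $\Pi g=g$. There exist $w_j\in\cH^{N+3-j}$ and a holomorphic $e_N(p)\in\cH^3$ such that
\[\cT(p)\,\Pi(p)\sum_{j<N}p^jw_j=g(p)-p^Ne_N(p).\]
\end{lemma}
\begin{proof}
Let $e_0=g$. Suppose that $e_j$ is holomorphic with values in $\cH^{N+3-j}$ and that $\Pi e_j=e_j$. Then $e_j(0)$ contains no harmonic of degree $\le L$. Theorem \ref{thmMi}(c) gives $w_j=\Pi(0)w_j\in\cH^{N+3-j}$ with $\cT(0)w_j=e_j(0)$. The function $e_{j+1}=p^{-1}\big(e_j-\cT(p)\Pi(p)w_j\big)$ has the required properties for the index $j+1$.
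\end{proof}

\section{The radial equation near zero energy}\label{secRad}
In this section $(\ell,m)$ is fixed and omitted. We use the positive integers $A=\ell+1-s$ and $B=\ell+1+s$. We have $\hat T(p)(wS)=(L_pw)S$, where
\begin{gather*}
L_p=-\Delta_r\partial_r^2-2\big((1-s)(r-M)+iam+p(r^2+a^2)\big)\partial_r-2(1-2s)pr+\lambda(p),\\
\lambda(p)=E(p)-a^2p^2-2iamp=(\ell+s)(\ell+1-s)-2iam\Big(1+\frac{s^2}{\ell(\ell+1)}\Big)p+O(p^2).
\end{gather*}
We define $\varrho(r,p)$ for $r>r_+$ by
\[\partial_r\log\varrho=\frac{2\big(iam-s(r-M)+p(r^2+a^2)\big)}{\Delta_r},\qquad \Delta_r\varrho=r^{2-2s}e^{ph}\tilde\varrho(1/r,p),\quad\tilde\varrho(0,p)=1 .\]
The function $\tilde\varrho$ is holomorphic. The Wronskian $[f,g]=\Delta_r\varrho\,(f'g-fg')$ satisfies
\begin{equation}\label{green}
\partial_r[f,g]=\varrho\,(fL_pg-gL_pf).
\end{equation}

With $Y=(\Delta_r\varrho)^{1/2}w$, the equation $L_pw=0$ becomes $Y''=VY$, where
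\[V=\frac{\big(iam+p(r^2+a^2)-s(r-M)\big)^2-(r-M)^2}{\Delta_r^2}+\frac{\lambda(p)+1-s+4spr}{\Delta_r}.\]
Expanding at infinity, we find
\[V=p^2+\frac{2p(s+2Mp)}{r-M}+\frac{\ell(\ell+1)}{(r-M)^2}-\frac{2iams^2p}{\ell(\ell+1)(r-M)^2}-\frac{2iams}{(r-M)^3}+\mathcal R,\]
where $\mathcal R$ denotes a term $p^2r^{-2}R_2+pr^{-3}R_1+r^{-4}R_0$ with $R_j$ holomorphic in $(1/r,p)$. The two terms containing $a$ can be removed by the same translation:
\begin{equation}\label{Vshift}
V=p^2+\frac{2p(s+2Mp)}{\tilde r}+\frac{\ell(\ell+1)}{\tilde r^2}+\mathcal R,\qquad \tilde r=r-M+\frac{iams}{\ell(\ell+1)} .
\end{equation}

In the variable $z=pr$, the equation $L_pw=0$ converges as $p\to0$ to
\begin{equation}\label{limit}
z^2w''+2\big((1-s)z+z^2\big)w'+\big(2(1-2s)z-(\ell+s)(\ell+1-s)\big)w=0 .
\end{equation}
Its exponents at $0$ are $\ell+s$ and $s-\ell-1$. The solution with exponent $\ell+s$ is $z^{\ell+s}F(z)$, where
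\begin{equation}\label{defF}
F(z)={}_1F_1(A;A+B;-2z)=\frac{(2\ell+1)!}{(A-1)!(B-1)!}\int_0^1e^{-2zt}t^{A-1}(1-t)^{B-1}\dd t .
\end{equation}
As $z\to+\infty$,
\begin{equation}\label{asyF}
F(z)\sim\frac{(2\ell+1)!}{(\ell+s)!}(2z)^{-A},\qquad e^{-2z}F(-z)\sim\frac{(2\ell+1)!}{(\ell-s)!}(2z)^{-B}.
\end{equation}

\subsection{Solutions near the horizon}
\begin{lemma}\label{lemHor}
There is $\delta_0>0$ such that for $|p|<\delta_0$, $g\in C^\infty([r_+,\infty))$ and $c\in\C$, the equation $L_pw=g$ has a unique smooth solution on $[r_+,\infty)$ with $w^{(\ell+s)}(r_+)=(\ell+s)!\,c$. It is holomorphic in $p$ and continuous in $g$.

Let $\psi(r,p)$ be the solution for $g=0$ and $c=1$. Then $\psi(\cdot,0)=P$. If $am=0$ and $s$ is a positive integer, then $P$ vanishes exactly to order $s$ at $r_+$ and $\partial_p\psi(r_+,0)\ne0$. Otherwise $P(r_+)\ne0$.
\end{lemma}
\begin{proof}
Let $\rho=r-r_+$ and $\gamma=s-2(iam+2Mr_+p)/d$. The Taylor coefficients in $\rho$ must satisfy
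\begin{equation}\label{rec}
-d(n+1)(n+1-\gamma)w_{n+1}+(\beta_n+O(p))w_n+O(p)w_{n-1}=g_n,\qquad\beta_n=(\ell+s-n)(\ell+1-s+n).
\end{equation}
We have $\beta_n\ne0$ for $n<\ell+s$. For small $p$, these first equations therefore determine $w_0,\dots,w_{\ell+s-1}$ from $w_{\ell+s}=c$. For $n\ge\ell+s$ we have $\Re(n+1-\gamma)>0$, so the other equations determine the remaining coefficients.

Subtracting a Taylor polynomial of large degree $K$, we reduce to $g=O(\rho^K)$. For $\vec w=(w,\rho w')$ the equation has the form $\rho\partial_\rho\vec w=\mathcal B\vec w+O(\rho^{K+1})$, with $\|\mathcal B\|\le c_0$ for $\rho\le1$. The propagator from $\rho'$ to $\rho>\rho'$ has norm at most $(\rho/\rho')^{c_0}$. For $K>c_0$, Duhamel's formula from $\rho=0$ thus gives a unique solution which is $O(\rho^{K+1})$. It is $C^K$ by the equation, and holomorphic in $p$. By uniqueness the resulting $w$ does not depend on $K$, so it is smooth.

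At $p=0$, \eqref{rec} gives the formula for $P$, and hence its order of vanishing. If $\gamma(0)=s$ is a positive integer, we differentiate in $p$ the equations with $n\le s-1$. This gives $\beta_{s-1}\partial_pw_{s-1}=-ds\,\gamma'(0)w_s\ne0$, and then $\partial_pw_n\ne0$ for $n=s-2,\dots,0$.
\end{proof}

If $g$ vanishes for large $r$, we define $\cQ_p(g)$ as the value of $[\psi,w]$ for large $r$, where $w$ is any smooth solution of $L_pw=g$. It is holomorphic in $p$. We have $\cQ_p(L_pw)=0$ if $w$ vanishes for large $r$. By \eqref{green},
\begin{equation}\label{Qint}
\cQ_p(g)=\int_{r_+}^\infty\varrho\,\psi\,g\dd r\qquad\text{if $g$ also vanishes near $r_+$.}
\end{equation}

\subsection{Solutions in the intermediate region}
We fix $R$ large, with $R>4/\delta_0$. For $r\ge R$ and $\vec w=(w,rw')$, the equation $L_pw=0$ reads
\[r\partial_r\vec w=\big(\mathcal B_0+O(|r|^{-1}+|pr|)\big)\vec w,\]
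where $\mathcal B_0$ is constant with eigenvalues $\ell+s>s-\ell-1$. This also holds for complex $r$. The error is integrable for $\dd r/r$ on $R\le|r|\le4/|p|$, uniformly in $p$. By Gr\"onwall's lemma, for $r_1,r_2$ on a common ray with $R\le|r_1|\le|r_2|\le4/|p|$,
\begin{equation}\label{gron}
|\vec w(r_2)|\le C|r_2/r_1|^{\ell+s}|\vec w(r_1)|,\qquad|\vec w(r_1)|\le C|r_1/r_2|^{s-\ell-1}|\vec w(r_2)| .
\end{equation}

\begin{lemma}\label{lemPhi}
There is a function $\Phi(x,z,\xi)$, holomorphic for $|x|<1/R$, $|z|<4$ and $\xi\in\C$, such that
\[\psi(r,p)=r^{\ell+s}\,\Phi(1/r,\,pr,\,p\log r)\qquad\text{for }|r|>R,\ |pr|<4 .\]
Moreover $\Phi(0,z,\xi)=(1-2M\xi+O(\xi^2))F(z)$.
\end{lemma}
\begin{proof}
Let $\mathbf w(r,p)$ be the row formed by the two solutions with Cauchy data $(1,0)$ and $(0,1)$ at $r=R$. Its monodromy is given by $\mathbf w(e^{2\pi i}r,p)=\mathbf w(r,p)\mathcal M(p)$. At $p=0$, the polynomial $P$ and the Frobenius solution $r^{-A}(1+O(1/r))$ are both single valued, so $\mathcal M(0)=1$. Decreasing $\delta_0$ and increasing $R$ if necessary, we can write $\mathcal M(p)=\exp(2\pi ip\Lambda(p))$ with $\Lambda$ holomorphic.

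The function $\Xi=r^{-\ell-s}\,\mathbf w\exp(-p\Lambda(p)\log r)$ is then single valued. By \eqref{gron}, it is a bounded holomorphic function of $(x,z)=(1/r,pr)$ on $\{0<|x|<1/R,\ |z|<4\}$. Hence it extends holomorphically to $x=0$. Writing $\psi=\mathbf w\,\vec c(p)$, we obtain the formula with
\[\Phi(x,z,\xi)=\Xi(x,z)\exp(\xi\Lambda(xz))\,\vec c(xz).\]

Let $p\to0^+$ with $z>0$ fixed. We see that the entries of $z^{\ell+s}\Xi(0,z)$ solve \eqref{limit}, so the entries of $\Xi(0,z)$ are multiples of $F$. Thus $\Phi(0,z,\xi)=\Phi(0,0,\xi)F(z)$, and $\Phi(0,0,0)=1$ since $P$ is monic.

It remains to compute $c:=2M+\partial_\xi\Phi(0,0,0)$. Write $(\Delta_r\varrho)^{1/2}\psi=Y_0+pY_1+\cdots$. The formula for $\psi$ gives expansions, which can be differentiated,
\[Y_0=\tilde r^{\ell+1}(1+O(r^{-1})),\qquad Y_1=a_1\tilde r^{\ell+2}+(a_0+c\log\tilde r)\,\tilde r^{\ell+1}+O(r^\ell\log r).\]
By \eqref{Vshift},
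\[Y_1''-\big(\ell(\ell+1)\tilde r^{-2}+O(r^{-4})\big)Y_1=\big(2s\tilde r^{-1}+O(r^{-3})\big)Y_0 .\]
If $\ell>0$, the equation for $Y_0$ forces $Y_0=\tilde r^{\ell+1}(1+O(r^{-2}))$. If $\ell=0$, then $s=0$. In both cases the right hand side has no term $\tilde r^{\ell-1}$. On the left hand side this term has coefficient $(2\ell+1)c$. So $c=0$.
\end{proof}

\subsection{Solutions near infinity}
From now on $|p|<\delta$, with $\delta$ small compared to $1/R$. Set $s'=s+2Mp$. In the variable $z=pr$, the equation for $Y$ is
\[\partial_z^2Y=\big(1+2s'z^{-1}+z^{-2}e(z,p)\big)Y,\]
with $e$ holomorphic and bounded for $|z|>1/4$. By the classical theory of irregular singular points \cite[Chapter 7]{Ol}, there are solutions of $L_pw=0$ of the form
\[\psi_\out=r^{-1}e^{-ph}\,\Omega_\out(pr,p),\qquad\psi_\inc=r^{2s-1}\,\Omega_\inc(-pr,p).\]
Here $\Omega_\out(z,p)$ and $\Omega_\inc(z,p)$ are holomorphic for $|z|>1/2$, $|\arg z|<5\pi/4$, and equal to $1+O(1/z)$ uniformly in $p$. They are obtained by a uniformly convergent iteration, so they are also holomorphic in $p$ and in any other parameter on which $e$ depends holomorphically. Cauchy's inequalities bound their $z\partial_z$ derivatives. We have $[\psi_\inc,\psi_\out]=2p$.

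The function $\psi_\out$ is defined for $|\arg p|\le\pi$, and extends to all $r>r_+$ by the equation. A superscript $\pm$ denotes a value at $p=e^{\pm i\pi}y$, with $0<y<\delta$.

\begin{lemma}\label{lemStokes}
We have $\psi_\out^+-\psi_\out^-=\kappa(-y)\,y^{2s-4My}\,\psi_\inc$, where $\kappa$ is holomorphic near $0$ and
\[\kappa(p)=4\pi i(-1)^{\ell-s}\,4^s\frac{(\ell-s)!}{(\ell+s)!}\,Mp+O(p^2).\]
\end{lemma}
\begin{proof}
The coefficients of the equation are single valued in $z$. The two determinations of the outgoing solution on $z=-\eta<0$ have the same leading behavior, so their difference is a multiple of the recessive solution:
\[\Omega_\out(e^{i\pi}\eta,p)-\Omega_\out(e^{-i\pi}\eta,p)=\kappa(p)\,e^{-2\eta}\eta^{2s'}\,\Omega_\inc(\eta,p).\]
Evaluating at a fixed large $\eta$ shows that $\kappa$ is holomorphic. Taking $\eta=yr$ gives the first claim.

Replacing $z$ by $\zeta=p\tilde r$ multiplies $\kappa$ by $1+O(p)$. By \eqref{Vshift},
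\[\partial_\zeta^2Y=\big(1+2s'\zeta^{-1}+\ell(\ell+1)\zeta^{-2}+p^2\zeta^{-2}\tilde e(\zeta,p)\big)Y,\]
with $\tilde e$ holomorphic and bounded. If we replace the factor $p^2$ by an independent parameter, the multiplier is holomorphic in this parameter. Dropping the last term therefore changes it by $O(p^2)$.

What remains is Whittaker's equation. It has the solution $e^{-\zeta}\zeta^{-s'}\Omega(\zeta)$, where
\[\Omega(\zeta)=\frac1{\Gamma(\ell+1+s')}\int_0^\infty e^{-t}\,t^{\ell+s'}\Big(1+\frac t{2\zeta}\Big)^{\ell-s'}\dd t .\]
Only $t>2\eta$ contributes to the jump across $\zeta=-\eta$. As $\eta\to\infty$ we get
\[\Omega(e^{i\pi}\eta)-\Omega(e^{-i\pi}\eta)\sim-2i\sin\big(\pi(\ell-s')\big)\frac{\Gamma(\ell+1-s')}{\Gamma(\ell+1+s')}\,e^{-2\eta}(2\eta)^{2s'} .\]
Since $\ell-s$ is an integer, $\sin(\pi(\ell-s'))=-(-1)^{\ell-s}2\pi Mp+O(p^3)$, and the result follows.
\end{proof}

We denote by $\mathcal E$ the algebra of functions $H(p,p\log p)$ with $H$ holomorphic near $(0,0)$. The values of such a function on either side of the cut belong to $\mathcal E$ as functions of $y$.

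\begin{lemma}\label{lemJost}
The function $J(p)=[\psi,\psi_\out]$ satisfies
\[J(p)=\frac{(2\ell+1)!}{(\ell+s)!}\,(2p)^{s-\ell}H_1(p),\qquad H_1\in\mathcal E,\quad H_1=1+2Mp\log p+O(p).\]
For $p=-y$, we have $(2p)^{-1}[\psi_\inc,\psi]=\frac{(2\ell+1)!}{(\ell-s)!}(2y)^{-B}H_2(y)$, with $H_2\in\mathcal E$ and $H_2=1+2My\log y+O(y)$.
\end{lemma}
\begin{proof}
We evaluate the first Wronskian at the complex point $r=2/p$, using Lemma \ref{lemPhi}. The factors $e^{\pm ph}$ cancel. We obtain $r^{\ell-s}$ times a holomorphic function of $p$ and $\xi=p\log(2/p)$. At $p=0$, this function is $1-2M\xi+O(\xi^2)$ times a Wronskian of two solutions of \eqref{limit}. That Wronskian is computed at infinity from the first formula in \eqref{asyF}. This gives $J$.

We evaluate the second Wronskian at $r=2/y$. Now $\xi=y\log y+O(y)$, and there remains a factor $e^{ph}=e^{-4}(1+4My\log y+O(y))$. The constant is given by the second formula in \eqref{asyF}.
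\end{proof}

\subsection{The jump across the cut}
\begin{prop}\label{propJump}
Let $g$ be smooth on $[r_+,\infty)$, zero for $r\ge r_1$, and holomorphic in $p$. For $0<|p|<\delta$ and $|\arg p|\le\pi$, there is a unique smooth solution of $L_pw=g$ which is a multiple of $\psi_\out$ for $r\ge r_1$, and there $w=\cQ_p(g)\psi_\out/J$. It is holomorphic in the slit disc, continuous up to each side of the cut, and bounded as $p\to0$ for bounded $r$. Moreover
\[w^+-w^-=-2\pi i\,\mu(y)\,\cQ_{-y}(g)\,\psi(r,-y),\]
where
\begin{equation}\label{mu}
\mu(y)=\frac{C_\ell}{(2\ell+1)!}\,y^{2\ell+2}H(y),\qquad H\in\mathcal E,\quad H=1+O(y).
\end{equation}
\end{prop}
\begin{proof}
We may assume $r_1\ge R$, and $J\ne0$ by Lemma \ref{lemJost}. Let $w_0$ be the solution of Lemma \ref{lemHor} with $c=0$. For $r\ge r_1$, the function $\cQ_p(g)\psi_\out/J-w_0$ has zero Wronskian with $\psi$, so it equals $c(p)\psi$. Then $w=w_0+c(p)\psi$ is the desired solution. It is unique because $J\ne0$.

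At $r=1/|p|$ we have $|\psi_\out|+|r\psi_\out'|\le C|p|$. By \eqref{gron}, this quantity is at most $C|p|^{s-\ell}$ at $r_1$. So $\psi_\out/J$ is bounded at $r_1$, and $c(p)$ is bounded.

We have $w^+-w^-=(c^+-c^-)\psi$, and for large $r$ this equals $\cQ_{-y}(g)\big(\psi^+_\out/J^+-\psi^-_\out/J^-\big)$. Taking the Wronskian with $\psi_\out^-$ and using Lemma \ref{lemStokes}, we find the jump formula with
\[\mu(y)=-\frac1{2\pi i}\frac{[\psi_\out^+,\psi_\out^-]}{J^+J^-}=\frac{y\,\kappa(-y)\,y^{2s-4My}}{\pi i\,J^+J^-}.\]
We insert Lemmas \ref{lemStokes} and \ref{lemJost}. Both $y^{-4My}$ and $H_1^+H_1^-$ equal $1-4My\log y+O(y)$, which gives \eqref{mu}.
\end{proof}

We finally describe $\Psi(r,y):=e^{-yh}\psi(r,-y)$ for all $r\ge r_+$. Let $\eta=yr$. For $r>R$ and $\eta<4$, Lemma \ref{lemPhi} gives
\begin{equation}\label{near}
\Psi=r^{\ell+s}\,e^{-2\eta-4My\log r}\,\Phi(1/r,-\eta,-y\log r).
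\end{equation}
For $\eta\ge1$, we use $2p\,\psi=[\psi_\inc,\psi]\,\psi^+_\out+J^+\psi_\inc$ and Lemma \ref{lemJost}. This gives
\begin{equation}\label{far}
\begin{gathered}
\Psi=r^{\ell+s}\eta^{-B}\,\Theta(\eta,y,y\log y),\\
\Theta=\frac{(2\ell+1)!}{(\ell-s)!\,2^B}H_2(y)\,\Omega_\out(e^{i\pi}\eta,-y)+H_3(y)\,e^{-2\eta}\eta^{2s-4My}\,\Omega_\inc(\eta,-y),
\end{gathered}
\end{equation}
with $H_3\in\mathcal E$. Thus $\Theta$ is holomorphic in its last two variables near $0$, it is bounded together with its $\eta\partial_\eta$ derivatives, and it converges as $\eta\to\infty$. The function $\eta^{-B}\Theta(\eta,0,0)$ equals $e^{-2\eta}F(-\eta)$: the two agree for $1<\eta<4$ by \eqref{near}, and both are analytic.

The function $\Phi(x,z,0)-\Phi(x,0,0)F(z)$ vanishes on $x=0$ and on $z=0$, so it is $O(xz)$. From \eqref{near}, \eqref{far}, and Lemma \ref{lemHor} for bounded $r$, we obtain for all $r\ge r_+$ and $0<y<\delta$:
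\begin{align}
\Psi&=O\big(r^{\ell+s}(1+yr)^{-B}\big),\label{E1}\\
\Psi&=P(r)e^{-2yr}F(-yr)+O\big(r^{\ell+s}(1+yr)^{-B}\,y\log(2+\min(r,1/y))\big).\label{E2}
\end{align}
These bounds also hold after applying powers of $r\partial_r$.

\section{Cauchy problem}\label{secCauchy}
In the coordinates $(t_0,r,\omega)$, with $t_0=v-h_0(r)$, we have
\[T_s=G\partial_{t_0}^2+T^{(1)}\partial_{t_0}+T^{(0)},\qquad G=\mathsf g(r)+a^2\cos^2\theta>0,\qquad T^{(1)}=D+2ias\cos\theta,\]
where $T^{(0)}$ contains no time derivative and
\begin{gather*}
\mathsf g=2(r^2+a^2)h_0'-\Delta_rh_0'^2-a^2,\qquad\mathsf b=\Delta_rh_0'-(r^2+a^2),\\
D=2\mathsf b\,\partial_r+\mathsf b'+2\big(a\partial_\phi-s(r-M)\big)h_0'+4sr-2a\partial_\phi .
\end{gather*}
For large $r$ we have $\mathsf b=0$ and $\mathsf g=(r^2+a^2)^2/\Delta_r-a^2$. The Laplace transform of $T_s(1_{t_0>0}\,u)$ is
\[f_0(p)=e^{-ph_0}\big(G(u_1+pu_0)+T^{(1)}u_0\big).\]
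For data which vanish for large $r$, we define
\begin{equation}\label{defQ}
Q_{\ell m}(p)=\cQ_p\big((f_0(p),S_{\ell m}(p))\big).
\end{equation}
The functional $Q_{\ell m}(0)$ is nonzero, by \eqref{Qint} with $u_0=0$.

Lemma \ref{lemPhi} and Cauchy's inequality on $|p|=1/r$ show that the Taylor coefficients of $\varrho\psi$ at $p=0$ grow polynomially in $r$. By \eqref{Qint}, the Taylor coefficients of $\cQ_p$ extend continuously to rapidly decaying functions, and those of $Q_{\ell m}$ extend continuously to $\mathscr S$. We denote by $Q^N_{\ell m}$ the Taylor polynomial of degree $N$.

\begin{prop}\label{propInv}
Let $N\ge1$ and $L\ge N+|s|+4$. If the data are in $\mathscr S$ and $Q^N_{\ell m}=0$ for all $\ell\le L$ and all $m$, then $u=O(r^{-1}\tau^{-N})$ and $ru$ has a limit as $r\to\infty$.
\end{prop}
\begin{proof}
We work with power series in $p$ modulo $p^{N+1}$. We claim that there are $w_0,\dots,w_N\in\cH^3$ such that, for $r\ge r_+$,
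\begin{equation}\label{formal}
(T^{(0)}+pT^{(1)}+p^2G)\sum_{j\le N}p^jw_j=e^{ph_0}f_0(p).
\end{equation}
We split $f_0$ using $\Pi(p)$ and the $\Pi_{\ell m}(p)$ with $\ell\le L$. For $\Pi f_0$, we apply Lemma \ref{lemHigh} (with $N+1$) to $e^{ph}\Pi f_0$ and multiply the result by $e^{p(h_0-h)}$. Each power of $p$ in this factor costs one power of $r$, so the coefficient of $p^j$ remains in $\cH^{N+4-j}$.

For $\ell\le L$, it is enough to solve $L_p\tilde w=g:=(f_0,S_{\ell m})$ with rapidly decaying coefficients. Suppose that $L_p\sum_{i<j}p^i\tilde w_i=g-p^je(p)$, with $j\le N$. Applying $\cQ_p$ and the hypothesis gives $\cQ_0(e(0))=0$. By \eqref{green}, a smooth solution of $L_0w=e(0)$ then satisfies $[P,w]=-\int_r^\infty\varrho Pe(0)$. So $(w/P)'$ decays rapidly, and so does $\tilde w_j=w-cP$ for a suitable constant $c$. This proves the claim.

Set $w_{-1}=-u_0$ and $w_{-2}=-u_1$. Then \eqref{formal} reads $T^{(0)}w_j+T^{(1)}w_{j-1}+Gw_{j-2}=0$ for $0\le j\le N$. Let $U$ be the solution with data $(-w_N,-w_{N-1})$. By the equation, $\partial_v^iU|_{\Sigma_0}=-w_{N-i}$ for $i\le N+2$. Hence $u=\partial_v^{N+1}U$ for $r\ge r_+$. Theorem \ref{thmMi}(d) gives $u=O(r^{-1/2}\tau^{-N-1})$, and we conclude by Lemma \ref{lemUp}.
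\end{proof}

\section{Contour deformation argument}\label{secContour}
The substitution $y=t/\tau$ and the inequality $(1+tr/\tau)^{-B}\le(1+r/\tau)^{-B}\max(1,t^{-B})$ give
\begin{equation}\label{intbound}
\int_0^\infty e^{-y\tau}y^{2\ell+2+n}|\log y|^j\,r^{\ell+s}(1+yr)^{-B}\dd y\le C\,W_\ell\,\tau^{-n}(\log\tau)^j .
\end{equation}
The same bound holds with additional powers of $y\tau$ in the integrand, which takes care of $\tau\partial_\tau$ derivatives. The contribution of $y\ge y_0>0$ is $O(r^{-1}\tau^{-\infty})$. We also record that
\begin{equation}\label{Wcomp}
c\,r^{-1}\tau^{-2\ell-3}\le W_\ell\le r^{-1}\tau^{-2},\qquad W_{\ell+1}=\frac r{\tau(\tau+r)}\,W_\ell .
\end{equation}

\begin{theorem}\label{thmRep}
Let $N\ge1$ and $L\ge N+|s|+4$, and let $\delta>0$ be small enough. For all data in $\mathscr S$,
\[u=\sum_{\ell\le L}\sum_{|m|\le\ell}u_{\ell m}+O(r^{-1}\tau^{-N}),\qquad
u_{\ell m}=\int_0^\delta e^{-y\tau}\mu_{\ell m}(y)\,Q^N_{\ell m}(-y)\,\Psi_{\ell m}(r,y)\,S_{\ell m}(-y)\dd y .\]
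Moreover, $r$ times the remainder has a limit as $r\to\infty$.
\end{theorem}
\begin{proof}
The statement involves finitely many continuous functionals on $\mathscr S$, and compactly supported data are dense. There are therefore compactly supported data with the same polynomials $Q^N_{\ell m}$. By Proposition \ref{propInv}, we may assume that the data have compact support. By \eqref{mu}, \eqref{E1}, \eqref{intbound} and \eqref{Wcomp}, we may then replace $Q^N_{\ell m}$ by $Q_{\ell m}$.

Let $f=T_s(\chi_0(t_0)u)$, where $\chi_0=0$ for $t_0\le0$ and $\chi_0=1$ for $t_0\ge1$. Then $f$ is smooth and compactly supported. The difference $\hat f-f_0$ is $\hat T(p)$ applied to the Laplace transform of $(\chi_0-1_{t_0>0})u$, which is smooth and vanishes for large $r$. Hence $Q_{\ell m}(p)=\cQ_p((\hat f,S_{\ell m}))$.

We use Theorem \ref{thmMi}(b). Let $\chi$ be a cutoff on $i\R$, equal to $1$ near $0$ and supported in $|p|<\delta$. The projectors $\Pi$ and $\Pi_{\ell m}$ commute with $R(p)$, by the uniqueness in Theorem \ref{thmMi}(a). We split the integral into three parts.

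\emph{High energies.} By Theorem \ref{thmMi}(a), $(1-\chi)R(p)e^{ph}\hat f$ is a Schwartz function of $p$ with values in $\cH^{1/2}$. It contributes $O(r^{-1/2}\tau^{-\infty})$.

\emph{High modes.} By Lemma \ref{lemHigh} with $N+1$,
\[R(p)\,\Pi e^{ph}\hat f=\Pi(p)\sum_{j\le N}p^jw_j+p^{N+1}R(p)e_{N+1}(p).\]
By Theorem \ref{thmMi}(a), this function and all its $p\partial_p$ derivatives are $C^N$ near $0$, with a bounded derivative of order $N+1$ away from $0$. After integration by parts, it contributes $O(r^{-1/2}\tau^{-N-1})$.

\emph{Low modes.} For $\ell\le L$, write $\Pi_{\ell m}R(p)e^{ph}\hat f=e^{ph}wS_{\ell m}$. Then $w$ is smooth at $r_+$ and $L_pw=(\hat f,S_{\ell m})$. For large $r$, $w$ is a combination of $\psi_\out$ and $\psi_\inc$. The function $e^{ph}\psi_\inc$ oscillates, and its $r\partial_r$ derivatives of high order are unbounded. Since $e^{ph}wS_{\ell m}\in\cH^{1/2}$, the coefficient of $\psi_\inc$ vanishes. So $w$ is the solution of Proposition \ref{propJump}.

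Let $\tilde\chi$ be an almost analytic extension of $\chi$. That is, $\tilde\chi\in C_c^\infty(\{|p|<\delta\})$ equals $1$ near $0$ and $\bar\partial\tilde\chi=O(|\Re p|^\infty)$. We apply Stokes' formula in each of the two quadrants of $\{\Re p<0\}$, which is allowed since $w$ is bounded near $p=0$. We get
\[\frac1{2\pi i}\int_{i\R}\chi\,e^{pv}wS_{\ell m}\dd p=-\frac1{2\pi i}\int_0^\delta\tilde\chi(-y)\,e^{-yv}(w^+-w^-)S_{\ell m}(-y)\dd y+I,\]
where $I$ is a constant times the integral of $\bar\partial\tilde\chi\;e^{p\tau}e^{ph}wS_{\ell m}$ over $\{\Re p<0\}$. On the support of $\bar\partial\tilde\chi$, $|p|$ is bounded below, and for large $r$
\[e^{ph}w=r^{-1}Q_{\ell m}(p)\,\Omega_\out(pr,p)/J(p)=O(r^{-1}).\]
Hence $I=O(r^{-1}\tau^{-\infty})$. By Proposition \ref{propJump} and \eqref{E1}, the first term is $u_{\ell m}+O(r^{-1}\tau^{-\infty})$.

We have shown that $u-\sum u_{\ell m}=O(r^{-1/2}\tau^{-N-1})$. Each $u_{\ell m}$ is a superposition of the exact solutions $e^{-yv}\psi(r,-y)S_{\ell m}(-y)$. Lemma \ref{lemUp} therefore applies to the difference and concludes the proof.
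\end{proof}

\section{Proofs of the main theorems}\label{secProofs}
We use Theorem \ref{thmRep} with $N$ so large that, by \eqref{Wcomp}, its remainder can be absorbed in the errors below.

\subsection{Price's law}
\begin{proof}[Proof of Theorem \ref{thmPrice}]
By assumption $Q^N_{km}=0$ for $k<\ell$. By \eqref{E1} and \eqref{intbound}, the terms with $k>\ell$ are $O(W_k)=O(W_\ell/\tau)$. For $k=\ell$, we have
\[\mu_{\ell m}(y)\,Q^N_{\ell m}(-y)\,S_{\ell m}(-y)=\frac{C_\ell}{(2\ell+1)!}\,y^{2\ell+2}\big(Q_{\ell m}(0)Y_{\ell m}+O(y)\big).\]
We replace $\Psi$ by the main term of \eqref{E2} and extend the integral to $(0,\infty)$. This produces the stated error, because $\log(2+\min(r,\tau/t))\le\log(2+\min(r,\tau))+|\log t|$. By \eqref{defF} and Euler's beta integral,
\begin{align*}
\int_0^\infty y^{2\ell+1}e^{-y(\tau+2r)}F(-yr)\dd y&=\frac{(2\ell+1)!^2}{(A-1)!(B-1)!}\int_0^1\frac{t^{A-1}(1-t)^{B-1}\dd t}{\big(t\tau+(1-t)(\tau+2r)\big)^{A+B}}\\
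&=\frac{(2\ell+1)!}{\tau^A(\tau+2r)^B}.
\end{align*}
Applying $-\partial_\tau$ gives the first formula.

By \eqref{far},
\begin{equation}\label{Psiscri}
\lim_{r\to\infty}r\Psi=\frac{(2\ell+1)!}{(\ell-s)!}(2y)^{-B}\big(1+2My\log y+O(y)\big).
\end{equation}
The second formula follows from
\[\int_0^\infty e^{-y\tau}y^A(1+2My\log y)\dd y=\frac{A!}{\tau^{A+1}}\Big(1-2M(A+1)\frac{\log\tau}\tau+O(\tau^{-1})\Big).\qedhere\]
\end{proof}

\subsection{Complete expansions}
\begin{proof}[Proof of Theorem \ref{thmFull}]
Let $\ell=|s|+i$. The factor $y^{-2\ell-2}\mu_{\ell m}Q^N_{\ell m}S_{\ell m}$ is a convergent power series in $y$ and $y\log y$.

Assume first that $r\le\tau$. By Lemmas \ref{lemHor} and \ref{lemPhi}, $\Psi$ is holomorphic in $y$ and $O(r^{\ell+s})$ for $|y|<\min(\delta,1/r)$. By Cauchy's inequalities and \eqref{E1}, for all $0<y<\delta$,
\[\Psi=\sum_{n<N}y^n\Psi_n(r)+O\big(r^{\ell+s}(yr)^N\big),\qquad\Psi_n=O(r^{\ell+s+n}).\]
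We multiply the two expansions and integrate term by term. This gives terms $\tau^{-2\ell-3-n}(\log\tau)^j$ with $j\le n$, whose coefficients are $O(r^{\ell+s+n})$, and a remainder $O(W_\ell(r\log\tau/\tau)^N)$. Since $W_\ell\le CW_{|s|}(r/\tau)^{2i}$, the first expansion follows after shifting $n$ by $2i$.

Assume now that $r\ge\tau^{1/2}$. We split the integral with a smooth partition of unity in $\eta=yr$, subordinate to $\{\eta<2\}$ and $\{\eta>1\}$. Consider the integrand divided by $e^{-y\tau}y^{2\ell+2}r^{\ell+s}$.

For $\eta<2$, we use \eqref{near} together with $y=\eta/r$ and $y\log y=(\eta\log\eta)/r-\eta(\log r)/r$. The quotient is then a holomorphic function of $(1/r,(\log r)/r)$ near $0$, uniformly in $\eta$. Its Taylor expansion has terms $r^{-n}(\log r)^jg_{nj}(\eta)$ with $j\le n$ and $g_{nj}$ bounded, and a remainder $O((r^{-1}\log r)^N)$.

For $\eta>1$, we use \eqref{far}. The quotient has an expansion with terms $\eta^{-B}y^n(\log y)^j\tilde g_{nj}(\eta)$, where $j\le n$ and $\tilde g_{nj}$ is bounded and has a limit at infinity. The remainder is $O(\eta^{-B}|y\log y|^N)$.

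By \eqref{intbound}, both remainders contribute $O(W_\ell(\log\tau/\min(r,\tau))^N)$. In the other terms, we substitute $y=t/\tau$ and $r=\tau/\varsigma$. They become sums of terms $r^{-1}\tau^{s-\ell-2-n}(\log\tau)^jV(\varsigma,\omega)$ with $j\le n$. As $\varsigma\to0$, the part of $V$ coming from $\eta<2$ is $O(\varsigma^{2\ell+3-B})$ and tends to $0$. The other part converges by dominated convergence. Since $W_\ell\le W_{|s|}\tau^{-i}$, the second expansion follows by keeping $N-i$ terms in the mode $\ell$ and shifting $n$ by $i$.
\end{proof}

\subsection{Mode coupling}
\begin{proof}[Proof of Theorem \ref{thmCoupling}]
We drop the index $m$. Only the $u_k$ with $k\ge\ell_0$ contribute to $\langle u,Y_\ell\rangle$, and when $s=0$ only those with $k-\ell$ even. We restrict to these $k$.

\emph{Step 1: order of vanishing of $Q_k$.} In the classes (D) and (S) respectively, the function $e^{ph_0}(f_0,S_k)$ equals
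\[g\,\big(\mathsf g\,S_k^{\ell'}+a^2(\cos^2\theta\,S_k)^{\ell'}\big)\qquad\text{and}\qquad(p\,\mathsf g\,g+Dg)\,S_k^{\ell'}+g\,\frac{E_k(p)-E_{\ell'}(0)}p\,S_k^{\ell'} .\]
Here a superscript $\ell'$ denotes the coefficient of $Y_{\ell'}$, and we used the eigenvalue equation in the second formula. We have $\langle\cos^2\theta\,Y_k,Y_{k+1}\rangle=c_{k+1}(b_k+b_{k+1})$, which vanishes if and only if $ms=0$. By Lemma \ref{lemAng}, $Q_k(p)=q_kp^{\nu_k}+O(p^{\nu_k+1})$, where
\begin{itemize}
\item $\nu_k=0$ in class (G);
\item $\nu_k=\max(|\ell'-k|-2,0)$ in class (D), except that $\nu_k=1$ if $|\ell'-k|=1$ and $m=0$;
\item $\nu_k=\max(|\ell'-k|-1,0)$ in class (S).
\end{itemize}

\emph{Step 2: the exponents.} We use \eqref{mu}, Lemma \ref{lemAng}, and \eqref{Psiscri} at null infinity. The contribution of $u_k$ to $\langle u,Y_\ell\rangle$ has the form $\gamma_kq_k\tau^{-n_k}+O(\tau^{-n_k-1}\log\tau)$, where
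\begin{align*}
n_k&=\ell+3+k+\nu_k+2\max(k-\ell,0)&&\text{at fixed }r,\\
n_k&=\ell+2-s+\nu_k+2\max(k-\ell,0)&&\text{at null infinity.}
\end{align*}
At $r=r_+$ with $m=0$ and $s>0$, the function $\Psi(r_+,y)$ has a simple zero at $y=0$ by Lemma \ref{lemHor}, and we add $1$ to $n_k$.

The constants $\gamma_k$ do not depend on the data. For $k\le\ell$, Lemmas \ref{lemAng} and \ref{lemHor} show that $\gamma_k\ne0$ at null infinity and at $r_+$, and that $\gamma_k\ne0$ at $r>r_+$ whenever $P_k(r)\ne0$.

We say that $k$ is dominant if it minimizes $n_k$. The numbers $\nu_k$ satisfy $|\nu_k-\nu_{k'}|\le|k-k'|$. So every dominant $k$ is at most $\ell$, and $\ell_0$ is dominant at fixed $r$. This gives
\[n=\ell+3+\ell_0+\nu_{\ell_0},\qquad n_{\mathscr I}=\ell+2-s+\min_{\ell_0\le k\le\ell}\nu_k ,\]
which are the values in the table. The leading coefficient is $\sum\gamma_kq_k$, summed over the dominant $k$.

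\emph{Step 3: the leading coefficient is not identically zero.} Class (G) contains class (D) with $\ell'=\ell_0$, which has the same exponents. It is therefore enough to treat (D) and (S).

For $g$ supported where $r$ is large, \eqref{Qint} gives $q_k=\int\varrho(r,0)P_k\sigma_k\,g\dd r$. Here $\varrho(r,0)$ does not depend on $k$, and $\sigma_k$ is a rational function of $r$. By Step 1 and Lemma \ref{lemAng}, we have the following for dominant $k$.
\begin{itemize}
\item In class (D), if $k=\ell'$, or if $k=\ell'-1$ and $m=0$, then $\sigma_k=c\,(r^2+a^2)^2/\Delta_r+c'$ with $c\ne0$.
\item In class (S), if $k=\ell'$, then $\sigma_k=2(iam-s(r-M))(r^2+a^2)/\Delta_r+4sr+c'$.
\item In all other cases $\sigma_k$ is constant, and it is nonzero if $k<\ell'$.
\end{itemize}
There are three cases.

(i) Assume class (D) with $m=0$ and $\ell'=\ell_0+1$, and assume also $\ell=\ell_0$ if we are at null infinity. The dominant indices are $\ell_0$ and possibly $\ell_0+1$. The functions $P_k\sigma_k$ grow exactly like $r^{k+s+2}$, so the dominant $q_k$ are linearly independent.

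(ii) Outside case (i), assume $\ell'>\ell_0$ at fixed $r$, or $\ell'>\ell$ at null infinity. All dominant $k$ are smaller than $\ell'$, and the corresponding $\sigma_k$ are nonzero constants. The polynomials $P_k$ have different degrees, so the dominant $q_k$ are again linearly independent.

(iii) It remains to treat $\ell'=\ell_0$ at fixed $r$, and $\ell'\le\ell$ at null infinity. Then $\ell'$ is dominant, and $\sigma_k$ is constant for the other dominant $k$. Except in class (S) with $s=m=0$, the function $\sigma_{\ell'}$ has a pole at $r_+$. By Lemma \ref{lemHor}, all the $P_k$ vanish to the same order at $r_+$. So $P_{\ell'}\sigma_{\ell'}$ is not a combination of the $P_k$, and $q_{\ell'}$ is not a combination of the other dominant $q_k$.

In class (S) with $s=m=0$, the only dominant index in case (iii) is $\ell'$. For $g$ supported in $r>r_+$, we have $q_{\ell'}=\int P_{\ell'}(2\mathsf bg'+\mathsf b'g)\dd r$. If this vanished for all $g$, then $\mathsf bP_{\ell'}^2$ would be constant. This is impossible, since $\mathsf bP_{\ell'}^2$ is nonzero at $r_+$ and zero for large $r$.

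In each case, some dominant $q_k$ with $\gamma_k\ne0$ lies outside the span of the other dominant ones. Hence $\sum\gamma_kq_k\ne0$.
\end{proof}

\end{document}
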